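\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imaginary}{Im}
\newcommand{\htheta}{\widehat{\theta}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\oUpsilon}{\overline{\Upsilon}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\II}{\mathit{II}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[An Obata theorem for the $Q^\prime$-curvature]{An Obata theorem and a Beckner--Onofri inequality for the $Q^\prime$-curvature}
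\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$Q$-prime curvature; $P$-prime operator; Sasaki--Einstein manifold; Obata theorem; Beckner--Onofri inequality; hypercontractivity}
\subjclass[2020]{Primary 32V05; Secondary 32V20, 53C25, 58J60}

\begin{abstract}
Case and Gover, and also Takeuchi, showed that Einstein contact forms have constant $Q^\prime$-curvature. We prove the converse, in all dimensions, on every compact CR manifold which admits an Einstein contact form of nonnegative Webster scalar curvature. We also show that the Einstein contact forms are precisely the minimisers of the associated functional. This extends the sharp Beckner--Onofri inequality of Branson, Fontana and Morpurgo from the sphere to all compact Sasaki--Einstein manifolds. On each such manifold other than the sphere, we obtain the inequality with an explicit and strictly smaller constant. The proofs rest on a product inequality for holomorphic forms on Ricci-flat K\"ahler cones. A Brieskorn sphere shows that the variational characterisation fails in negative curvature.
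\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The $P^\prime$-operator and the $Q^\prime$-curvature are the CR counterparts of the critical GJMS operator and of Branson's $Q$-curvature. They originate in work of Branson, Fontana and Morpurgo on the sphere~\cite{BFM}, and were constructed on three-manifolds by Case and Yang~\cite{CaseYang} and in all dimensions by Hirachi~\cite{Hirachi}. Let $(M^{2n+1},H,\theta)$ be a pseudo-Einstein manifold and let $\mP$ be its space of smooth real CR pluriharmonic functions. Our CR manifolds are always connected, strictly pseudoconvex and without boundary. The pseudo-Einstein contact forms on $(M,H)$ are the forms $\htheta=e^\Upsilon\theta$ with $\Upsilon\in\mP$, and their $Q^\prime$-curvatures satisfy
\begin{equation}
 \label{eqn:transformation}
 e^{(n+1)\Upsilon}\hQ^\prime = Q^\prime + P^\prime\Upsilon + \frac12P_{2n+2}(\Upsilon^2).
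\end{equation}
Here $P_{2n+2}$ is the critical CR GJMS operator~\cite{GoverGraham}, which is formally self-adjoint and annihilates $\mP$.

Suppose that $M$ is compact. Write $\dvol_\theta=\theta\wedge d\theta^n$, let $\mu$ be the probability measure proportional to $\dvol_\theta$, and set $\oUpsilon=\int\Upsilon\,d\mu$. We say that $\hQ^\prime$ is \emph{constant modulo $\mP^\perp$} if there is a $q\in\bR$ such that $\int(\hQ^\prime-q)v\dvol_{\htheta}=0$ for all $v\in\mP$. This is the Euler equation of the functional
\begin{multline}
 \label{eqn:II}
 \II(\Upsilon) = \int_M\left(\Upsilon P^\prime\Upsilon+2Q^\prime\Upsilon\right)\dvol_\theta \\ - \frac{2}{n+1}\left(\int_MQ^\prime\dvol_\theta\right)\log\int_Me^{(n+1)\Upsilon}d\mu
\end{multline}
on $\mP$. In dimension three, Case, Hsiao and Yang~\cite{CHY} showed that $\II$ has a minimiser under natural positivity assumptions.

A contact form is \emph{Einstein} if it is pseudo-Einstein and torsion-free. Its Webster scalar curvature $R$, and hence $P=R/2(n+1)$, is then constant. For such contact forms, Case and Gover~\cite[Theorem~1.1]{CaseGover} and, by another method, Takeuchi~\cite{Takeuchi} factorised the CR GJMS operators and proved that
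\begin{equation}
 \label{eqn:case_gover}
 P^\prime = n!\left(\frac2n\right)^{n+1}\prod_{\ell=0}^n\left(-\Delta_b+2\ell P\right), \qquad Q^\prime=(n!)^2\left(\frac{4P}{n}\right)^{n+1}.
\end{equation}
In particular, Einstein contact forms have constant $Q^\prime$-curvature and are critical points of $\II$. When $P\geq0$, it also follows that $P^\prime\geq0$ with $\ker P^\prime=\bR$, and that the total $Q^\prime$-curvature is at most that of the sphere~\cite[Corollary~1.2]{CaseGover}.

These results do not say whether an Einstein contact form is the only critical point of $\II$, or whether it is a minimiser. On the sphere both questions are settled. The inequality $\II\geq0$ and its cases of equality are due to Branson, Fontana and Morpurgo~\cite{BFM}. Recently Chen and Lu~\cite{ChenLu} and Li and Sun~\cite{LiSun} found the sharp improvements of that inequality under moment constraints. Chen and Lu also proved a global stability estimate and showed that centred critical points are constant, which classifies all critical points on the sphere. These arguments use the automorphisms of the ball or multiplication by the coordinate functions. Neither is available on a general Einstein pseudohermitian manifold.

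The purpose of this article is to answer both questions whenever $P\geq0$. Our first result strengthens the statement of Case and Gover about $Q^\prime$ to an equivalence.

\begin{thm}
 \label{thm:obata}
 Let $(M^{2n+1},H,\theta)$, $n\geq1$, be a compact Einstein pseudohermitian manifold with $P\geq0$, and let $\htheta=e^\Upsilon\theta$ be pseudo-Einstein. The following are equivalent:
 \begin{enumerate}
  \item $\htheta$ is Einstein;
  \item $\hQ^\prime$ is constant;
  \item $\hQ^\prime$ is constant modulo $\mP^\perp$;
  \item $\Upsilon$ minimises $\II$ on $\mP$;
  \item either $\Upsilon$ is constant, or $(M,H,\theta)$ is the standard CR sphere up to a constant scale and $\htheta$ is a constant multiple of the pullback of $\theta$ by a CR automorphism.
 \end{enumerate}
 The minimum of $\II$ is zero.
\end{thm}

The case $P=0$ is a direct consequence of~\eqref{eqn:case_gover}. The new content is the case when $P>0$ and $M$ is not covered by the sphere. Up to scale, the manifolds with $P>0$ are the Sasaki--Einstein manifolds, of which there are many non-spherical examples in each odd dimension at least five~\cite{BoyerGalicki}. We do not assume that the Reeb flow is periodic, and we impose no curvature condition on $\htheta$.

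Theorem~\ref{thm:obata} is an analogue of Obata's theorem on metrics of constant scalar curvature in an Einstein conformal class~\cite{Obata1971}. For the Webster scalar curvature, the corresponding result is due to Jerison and Lee~\cite{JerisonLee} on the sphere and to Wang~\cite{Wang} in general. On conformally Einstein Riemannian manifolds of positive scalar curvature, V\'etois~\cite{Vetois} treated the $Q$-curvature of order four and Lin and Wu~\cite{LinWu} that of order six. Those proofs use divergence identities adapted to the order of the equation. The equation in Theorem~\ref{thm:obata} has order $2n+2$, and our proof is the same for all $n$.

We deduce Theorem~\ref{thm:obata} from a quantitative statement. Suppose that $P>0$ and rescale $\theta$ so that $P=n/2$. Then the metric $g=\theta^2+\frac12d\theta(\cdot,J\cdot)$ satisfies $\Ric=2ng$. Let $D$ be its diameter and let $n\lambda_1$ be the least positive eigenvalue of $-\Delta_b$ on $\mP$. Set
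\begin{equation}
 \label{eqn:delta_eta}
 \delta=\lambda_1-1, \qquad \eta = 1-\left(\frac{\int_0^{D/2}\cos^{2n}t\,dt}{\int_0^{\pi/2}\cos^{2n}t\,dt}\right)^{\frac{2}{2n+1}} .
\end{equation}
Both numbers vanish on the standard sphere and are positive otherwise; see Section~\ref{sec:bg}. Therefore
\begin{equation}
 \label{eqn:c}
 c_M = (n+1)\int_0^1(1-\beta)^n\left(\frac{n\beta+\delta}{n+\delta}\right)^{\eta\delta}d\beta
\end{equation}
equals one on the standard sphere, and $0<c_M<1$ in every other case.

\begin{thm}
 \label{thm:onofri}
 Let $(M^{2n+1},H,\theta)$ be a compact Einstein pseudohermitian manifold with $P>0$. Every $\Upsilon\in\mP$ satisfies
 \begin{equation}
  \label{eqn:key}
  \frac{\int_Me^{(n+1)\Upsilon}(-\Delta_b\Upsilon)\,d\mu}{\int_Me^{(n+1)\Upsilon}\,d\mu} \leq \frac{c_M}{Q^\prime}\int_M(-\Delta_b\Upsilon)\,P^\prime\Upsilon\,d\mu
 \end{equation}
 and
 \begin{equation}
  \label{eqn:onofri}
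  \log\int_Me^{(n+1)(\Upsilon-\oUpsilon)}\,d\mu \leq \frac{(n+1)c_M}{2Q^\prime}\int_M\Upsilon\,P^\prime\Upsilon\,d\mu .
 \end{equation}
\end{thm}

On the sphere, \eqref{eqn:onofri} is the sharp inequality of~\cite{BFM}. On all other Sasaki--Einstein manifolds, the strict inequality $c_M<1$ yields global stability of the minimiser, and uniqueness beyond the geometric value $t=1$ of the parameter in the mean field equation.

\begin{cor}
 \label{cor:stability}
 Let $(M^{2n+1},H,\theta)$ be as in Theorem~\ref{thm:onofri} and let $\Upsilon\in\mP$. Then
 \begin{equation}
  \label{eqn:stability}
  \II(\Upsilon)\geq(1-c_M)\int_M\Upsilon\,P^\prime\Upsilon\dvol_\theta .
 \end{equation}
 Moreover, if $t<1/c_M$ and
 \begin{equation}
  \label{eqn:mean_field}
  P^\prime\Upsilon+tQ^\prime = tQ^\prime\frac{e^{(n+1)\Upsilon}}{\int_Me^{(n+1)\Upsilon}d\mu} \mod\mP^\perp,
 \end{equation}
 then $\Upsilon$ is constant.
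\end{cor}

The assumption $P\geq0$ in Theorem~\ref{thm:obata} cannot be dropped. It cannot even be replaced by the conclusions of~\cite[Corollary~1.2]{CaseGover}, as the next result shows. Note that $16\pi^2$ is the total $Q^\prime$-curvature of the standard three-sphere.

\begin{prop}
 \label{prop:example}
 There is a compact embeddable Einstein pseudohermitian three-manifold with $P<0$ such that $P^\prime\geq0$, $\ker P^\prime=\bR$ and $\int Q^\prime\dvol_\theta<16\pi^2$, but $\min\II<0$. If $\Upsilon$ is a minimiser, then $e^\Upsilon\theta$ has constant $Q^\prime$-curvature modulo $\mP^\perp$ and is not Einstein.
\end{prop}

Let us describe the proof of Theorem~\ref{thm:onofri}. The cone over $M$ is a Ricci-flat K\"ahler manifold, and $(n+1)\Upsilon=F+\overline F$ for a function $F$ which is holomorphic on the unit ball of the cone. There is a scale $N_s$, $s>0$, of squared norms of holomorphic forms on this ball. When $M$ is the sphere, $N_s$ has reproducing kernel $(1-z\cdot\overline w)^{-s}$. The factorisation~\eqref{eqn:case_gover} identifies~\eqref{eqn:key} with
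\[ N_{n+2}(e^F\,dF)\leq c_M\,N_{n+1}(e^F)\,N_1(dF) . \]
Inequality~\eqref{eqn:onofri} then follows by integration along the heat flow of $\Delta_b$.

Product inequalities of this kind go back to Carleman~\cite{Carleman}. On the Euclidean ball they follow by multiplying reproducing kernels (cf.\ \cite{Burbea}), and the quantity $N_{n+2}(e^F\,dF)$ is a multiple of the radial energy which is estimated in~\cite{ChenLu,LiSun}. On a general cone we have no formula for the kernels. Instead, we prove in Section~\ref{sec:hyper} a product inequality for Gaussian measures on the cone, and we transfer it to the ball in Section~\ref{sec:product} by averaging the parameters of the Gaussians against Gamma distributions. The theorems are proved in Section~\ref{sec:proofs}, and Proposition~\ref{prop:example} in Section~\ref{sec:dim3}.

\section{Background}
\label{sec:bg}

We use the conventions of~\cite{CaseGover}. Thus $T$ is the Reeb field, $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$, and $\Delta_b=\nabla^\gamma\nabla_\gamma+\nabla_\gamma\nabla^\gamma$ is nonpositive. The operator $-\Delta_b+inT$ is twice the Kohn Laplacian, so on a compact manifold its kernel is the space of CR functions. All CR functions below are smooth. We write
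\[ m=n+1, \qquad (s)_\lambda=\frac{\Gamma(s+\lambda)}{\Gamma(s)} \quad (s>0,\ \lambda\geq0) . \]
The letter $C$ denotes a constant which may change from line to line.

\subsection{The cone over an Einstein contact form}
\label{subsec:cone}

The validity of Theorems~\ref{thm:obata} and~\ref{thm:onofri} and of Corollary~\ref{cor:stability} is unaffected by a constant rescaling of $\theta$. Until the end of Section~\ref{sec:product}, we assume that $(M^{2n+1},H,\theta)$ is compact and Einstein with $P=n/2$.

We recall some standard facts~\cite{BoyerGalicki,Takeuchi}. The metric $g$ satisfies $\Ric=2ng$, its normalised volume measure is $\mu$, the field $T$ is Killing, and
\begin{equation}
 \label{eqn:laplacians}
 \Delta_g=2\Delta_b+T^2 .
\end{equation}
The cone $\mC=(0,\infty)\times M$, with the metric $dr^2+r^2g$, is a Ricci-flat K\"ahler manifold of complex dimension $m$. Its complex structure maps $E=r\partial_r$ to $T$ and induces the given CR structure on $M=\{r=1\}$. Its Laplacian is
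\begin{equation}
 \label{eqn:cone_laplacian}
 \Delta=r^{-2}\left(E^2+2nE+\Delta_g\right).
\end{equation}
From now on $\nabla$ is the Levi-Civita connection of $\mC$. For $\zeta\in\bC$, let $\varphi_\zeta$ be the time-one flow of $(\Real\zeta)E+(\Imaginary\zeta)T$. This is a holomorphic action of $\bC$ on $\mC$, and $\varphi_\zeta$ multiplies lengths by $e^{\Real\zeta}$.

We call $M$ \emph{round} if $(M,g)$ is isometric to the unit sphere. In that case $\mC$ is $\bR^{2m}\setminus\{0\}$ and its parallel complex structure is constant, so $(M,H,\theta)$ is the standard CR sphere. By the theorems of Myers and Cheng~\cite{Cheng}, $D\leq\pi$ with equality exactly when $M$ is round. Hence $0\leq\eta<1$, and $\eta=0$ if and only if $M$ is round. Myers' theorem also gives $H^1(M;\bR)=0$.

\subsection{CR functions and the $P^\prime$-operator}

For $\lambda\in\bR$, let $\mH_\lambda$ be the space of CR functions $F$ on $M$ such that $TF=i\lambda F$.

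\begin{lem}
 \label{lem:expansion}
 The set of $\lambda$ with $\mH_\lambda\neq0$ is a locally finite subset of $\{0\}\cup[1,\infty)$. Moreover, $\mH_0=\bC$, and $\mH_1\neq0$ if and only if $M$ is round. Every CR function has an expansion $F=\sum F_\lambda$ with $F_\lambda\in\mH_\lambda$ and
 \begin{equation}
  \label{eqn:rapid}
  \sum_\lambda(1+\lambda)^k\lVert F_\lambda\rVert_{C^k(M)}<\infty \qquad\text{for all integers $k\geq0$}.
 \end{equation}
 Every element of $\mP$ is the real part of a CR function on $M$.
\end{lem}

\begin{proof}
 On $\mH_\lambda$ we have $-\Delta_b=n\lambda$. Thus $\lambda\geq0$ if $\mH_\lambda\neq0$, and~\eqref{eqn:laplacians} gives $-\Delta_g=\lambda(\lambda+2n)$ on $\mH_\lambda$. By the theorem of Lichnerowicz and Obata~\cite{Obata1962}, the first positive eigenvalue of $-\Delta_g$ is at least $2n+1$, with equality only if $M$ is round. On the round sphere, $\mH_1$ contains the linear functions. This proves the first two assertions, which were observed in~\cite{GMSY}.

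 The operators $\Delta_g$ and $T$ commute, and $-\Delta_b+inT$ is a polynomial in them. Hence the components of a CR function in their joint eigenspaces are CR functions. Since $\lambda\mapsto\lambda(\lambda+2n)$ is injective on $[0,\infty)$, the resulting series $\sum F_\lambda$ is the expansion of $F$ in eigenfunctions of $\Delta_g$. Now~\eqref{eqn:rapid} follows from elliptic estimates and Weyl's law.

 Finally, real CR functions are locally constant. The local conjugates of an element of $\mP$ therefore define a class in $H^1(M;\bR)=0$, and so can be chosen to patch together.
\end{proof}

Since $T$ is skew-adjoint, the spaces $\mH_\lambda$, $\lambda\geq0$, and $\overline{\mH_\lambda}$, $\lambda>0$, are mutually orthogonal in $L^2(\mu)$. By~\eqref{eqn:case_gover}, $P^\prime$ annihilates constants, and for $\lambda>0$,
\begin{equation}
 \label{eqn:spectrum}
 -\Delta_b=n\lambda \quad\text{and}\quad \frac{P^\prime}{Q^\prime}=\frac{(\lambda)_m}{n!} \qquad\text{on }\mH_\lambda\oplus\overline{\mH_\lambda}.
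\end{equation}
Compact Sasakian manifolds embed in Euclidean space~\cite{MarinescuYeganefar}, so nonconstant CR functions exist, and $\lambda_1$ is the least $\lambda>0$ with $\mH_\lambda\neq0$. By Lemma~\ref{lem:expansion}, $\delta\geq0$ with equality if and only if $M$ is round.

\subsection{Series of holomorphic forms}

Let $j\in\{0,1\}$. We normalise the Hermitian norm on holomorphic one-forms so that $4|dF|^2=\Delta|F|^2$ for holomorphic $F$. A holomorphic $j$-form $\sigma$ on $\mC$ has \emph{degree} $\lambda$ if
\[ \varphi_\zeta^\ast\sigma=e^{(\lambda+j)\zeta}\sigma \qquad\text{for all $\zeta\in\bC$}. \]
In that case $|\nabla^k\sigma|$ is $r^{\lambda-k}$ times a function on $M$. Since $\varphi_\zeta$ is an isometry for imaginary $\zeta$, two $j$-forms of different degrees are $L^2(\mu)$-orthogonal on each level set of $r$. We write
\[ \lVert\sigma\rVert^2=\int_M|\sigma|^2\,d\mu, \qquad [\sigma]=\sup_M\left(|\sigma|+|\nabla\sigma|+|\nabla^2\sigma|\right). \]

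By a \emph{series} we mean a sum $\sigma=\sum\sigma_\lambda$, indexed by a locally finite subset of $[0,\infty)$, in which $\sigma_\lambda$ is a holomorphic $j$-form of degree $\lambda$. We say that $\sigma$ is
\begin{itemize}
 \item \emph{rapidly convergent} if $\sum(1+\lambda)^k[\sigma_\lambda]<\infty$ for all $k$;
 \item \emph{of exponential type} if $\sum x^\lambda[\sigma_\lambda]\leq Ce^{Cx}$ for all $x\geq1$.
\end{itemize}
Series of the first kind converge on $\{r\leq1\}$, and those of the second kind converge on $\mC$. In both cases orthogonality shows that the sum determines the terms. If $G$ is a series of functions and $\tau$ is a series of one-forms, their product is the series with terms $(G\tau)_\nu=\sum_{\lambda+\lambda^\prime=\nu}G_\lambda\tau_{\lambda^\prime}$. Each of the two classes is closed under such products.

We identify $F_\lambda\in\mH_\lambda$ with the function $r^\lambda F_\lambda$ on $\mC$, which is holomorphic of degree $\lambda$. By Lemma~\ref{lem:expansion}, a CR function $F$ thereby extends to $\{r\leq1\}$ as a rapidly convergent series. Its differential $dF=\sum_{\lambda>0}dF_\lambda$ is also rapidly convergent, and each nonzero $dF_\lambda$ has degree $\lambda-1\geq\delta$. Integrating~\eqref{eqn:cone_laplacian} over $M$ gives
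\begin{equation}
 \label{eqn:dF_norm}
 \lVert dF_\lambda\rVert^2=\frac14\int_M\Delta|F_\lambda|^2\,d\mu=\lambda(\lambda+n)\lVert F_\lambda\rVert^2 .
\end{equation}
The extension of the CR function $e^F$ is the exponential of the extension of $F$. Indeed, for $x\in M$, the difference of these two functions at $\varphi_\zeta(x)$ is continuous for $\Real\zeta\leq0$, holomorphic for $\Real\zeta<0$, and zero for $\Real\zeta=0$. It therefore vanishes by Schwarz reflection.

\section{Hypercontractivity on the cone}
\label{sec:hyper}

For $a>0$, consider the Gaussian probability measure
\[ d\gamma_a=\frac{2a^m}{n!}e^{-ar^2}r^{2n+1}\,dr\,d\mu \]
on $\mC$. We have $\int r^{2\lambda}d\gamma_a=(m)_\lambda a^{-\lambda}$. Hence every series $\sigma$ of exponential type satisfies
\begin{equation}
 \label{eqn:parseval}
 \int_{\mC}|\sigma|^2\,d\gamma_a=\sum_\lambda(m)_\lambda\,a^{-\lambda}\lVert\sigma_\lambda\rVert^2 .
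\end{equation}

\subsection{A logarithmic Sobolev inequality}

For a positive function $\psi$ with $Z=\int\psi\,d\gamma_b<\infty$, set $\Ent_b(\psi)=\int\psi\log\psi\,d\gamma_b-Z\log Z$. We transplant Gross' inequality to $\mC$ by symmetrising on each level set of $r$. When $M$ is not round, this improves the coefficient of the derivatives tangent to $M$.

\begin{lem}
 \label{lem:lsi}
 Let $b>0$ and let $\psi$ be a smooth positive function on $\mC$ such that $\psi$ and $|\nabla\psi|^2/\psi$ are $\gamma_b$-integrable. Then
 \[ 4b\Ent_b(\psi)\leq(1-\eta)\int_{\mC}\frac{|\nabla\psi|^2}{\psi}\,d\gamma_b+\eta\int_{\mC}\frac{(\partial_r\psi)^2}{\psi}\,d\gamma_b . \]
\end{lem}

\begin{proof}
 Let $S$ be the unit sphere of $\bR^{2m}$ and let $\mu_S$ be its normalised measure. Since $\Ric=2ng$, the isoperimetric inequality of B\'erard, Besson and Gallot~\cite{BBG} applies. It states that if $\Omega\subset M$ is a smooth domain and $\Omega^\ast\subset S$ is a cap with $\mu_S(\Omega^\ast)=\mu(\Omega)$, then
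 \[ \frac{\operatorname{Area}(\partial\Omega)}{\operatorname{Vol}(M,g)}\geq(1-\eta)^{-1/2}\,\frac{\operatorname{Area}(\partial\Omega^\ast)}{\operatorname{Vol}(S)} , \]
 with $\eta$ as in~\eqref{eqn:delta_eta}. Given a smooth positive function $u$ on $M$, let $u^\ast$ be its equimeasurable rearrangement on $S$ as a nonincreasing function of the distance from a fixed pole. The usual coarea argument (see~\cite[Chapter~IV]{Berard}) converts the isoperimetric inequality into the P\'olya--Szeg\H{o} inequality
 \begin{equation}
  \label{eqn:polya_szego}
  \int_S|du^\ast|^2\,d\mu_S\leq(1-\eta)\int_M|du|_g^2\,d\mu .
 \end{equation}
 Also, by the Hardy--Littlewood inequality, rearrangement does not increase $L^2$-distances.

 Now put $u=\sqrt\psi$ and define $U$ on $\bR^{2m}\setminus\{0\}$ by $U(r,\cdot)=u(r,\cdot)^\ast$. Applying the last observation to difference quotients in $r$ shows that $U$ has a weak radial derivative, and that $\int_S(\partial_rU)^2d\mu_S\leq\int_M(\partial_ru)^2d\mu$ for almost every $r$. Let $\gamma_b^0$ be the probability measure on $\bR^{2m}$ proportional to $e^{-b|x|^2}dx$. Together with~\eqref{eqn:polya_szego}, this gives
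 \[ \int|\nabla U|^2\,d\gamma_b^0\leq\int_{\mC}\left((1-\eta)|\nabla u|^2+\eta(\partial_ru)^2\right)d\gamma_b . \]
 A point is removable for $W^{1,2}$ in dimension $2m\geq4$, so $U\in W^{1,2}(\bR^{2m},\gamma_b^0)$. Gross' logarithmic Sobolev inequality~\cite{Gross1975} bounds the entropy of $U^2$ with respect to $\gamma_b^0$ by $b^{-1}\int|\nabla U|^2d\gamma_b^0$. By equimeasurability, that entropy is $\Ent_b(\psi)$. The result follows because $\nabla u=\nabla\psi/(2\sqrt\psi)$.
\end{proof}

\subsection{Holomorphic forms}

For functions on $\bC^m$, the next result is Janson's strong hypercontractivity~\cite{Janson}. Its derivation from a logarithmic Sobolev inequality, by differentiating in the exponent, follows Carlen~\cite{Carlen} and Gross~\cite{Gross1999}; see~\cite{GKL} for log-subharmonic functions. Our additional ingredient is subharmonicity along the orbits of $\varphi_\zeta$, which converts the gain in Lemma~\ref{lem:lsi} into a factor less than one.

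\begin{prop}
 \label{prop:hyper}
 Let $\alpha\geq0$ and let $\sigma$ be a series of $j$-forms of exponential type whose terms have degree at least $\alpha$. For all $a>0$ and $q\geq1$,
 \[ \left(\int_{\mC}|\sigma|^{2q}\,d\gamma_{qa}\right)^{1/q}\leq\left(\frac{n/q+\alpha}{n+\alpha}\right)^{\eta\alpha}\int_{\mC}|\sigma|^2\,d\gamma_a . \]
\end{prop}

\begin{proof}
 Fix $\varepsilon>0$ and set $w=|\sigma|^2+\varepsilon r^{2\alpha}$. For $p\in[1,q]$, write
 \[ \psi=w^p, \qquad b=pa, \qquad Z=\int_{\mC}\psi\,d\gamma_b, \qquad W(r)=\int_M\psi(r,\cdot)\,d\mu . \]
 The hypotheses give $r^k|\nabla^kw|\leq Cr^{2\alpha}e^{Cr}$ for $k=0,1,2$. Since $w\geq\varepsilon r^{2\alpha}$, each of
 \[ \psi, \qquad \psi\,\lvert\log\psi\rvert, \qquad r|\nabla\psi|, \qquad r^2|\nabla\psi|^2/\psi, \qquad r^2|\nabla^2\psi| \]
 is at most $Ce^{Cr}$, where $C$ may depend on $\varepsilon$ but not on $p$. The radial density of $\gamma_b$ is a multiple of $r^{2n+1}e^{-br^2}$. Hence Lemma~\ref{lem:lsi} applies, all integrals below converge, $Z$ may be differentiated under the integral sign, and the integrations by parts have no boundary terms.

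 First, we claim that $\Delta\log w\geq0$. Since $\sigma$ is holomorphic and $\mC$ is Ricci-flat and K\"ahler, the function $w_1=|\sigma|^2$ satisfies $\Delta w_1=4|\nabla^{1,0}\sigma|^2$ and $\partial w_1=\langle\nabla^{1,0}\sigma,\sigma\rangle$. Thus $\Delta w_1\geq0$ and $|\nabla w_1|^2=4|\partial w_1|^2\leq w_1\Delta w_1$. By~\eqref{eqn:cone_laplacian}, $w_2=\varepsilon r^{2\alpha}$ also satisfies $\Delta w_2\geq0$ and $|\nabla w_2|^2\leq w_2\Delta w_2$. Therefore
 \[ |\nabla w|\leq\sqrt{w_1\Delta w_1}+\sqrt{w_2\Delta w_2}\leq\sqrt{w\,\Delta w}, \]
 which is the claim. It follows that
 \begin{equation}
  \label{eqn:full_gradient}
  \frac{|\nabla\psi|^2}{\psi}\leq\Delta\psi .
 \end{equation}

 Second, we estimate the radial derivative. For $x\in M$,
 \[ \left(r^{-2\alpha}w\right)(\varphi_\zeta(x))=\Bigl|\sum_\lambda e^{(\lambda-\alpha)\zeta}\sigma_\lambda(x)\Bigr|^2+\varepsilon . \]
 This is the squared norm of a nowhere vanishing vector-valued holomorphic function of $\zeta$, so its logarithm is subharmonic. Since $(E^2+T^2)\log r=0$, we obtain
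 \[ (E^2+T^2)\log\psi\geq0, \qquad (E^2+T^2)\left(r^{-2p\alpha}\psi\right)\geq0 . \]
 The first inequality gives $(E\psi)^2/\psi\leq(E^2+T^2)\psi$. The terms $T^2\psi$ and $\Delta_g\psi$ integrate to zero over $M$, so~\eqref{eqn:cone_laplacian} yields
 \begin{equation}
  \label{eqn:radial_gradient}
  \int_{\mC}\frac{(\partial_r\psi)^2}{\psi}\,d\gamma_b\leq\int_{\mC}\Delta\psi\,d\gamma_b-2nY, \qquad Y:=\int_{\mC}r^{-2}E\psi\,d\gamma_b .
 \end{equation}
 The second inequality shows that $r^{-2p\alpha}W$ is a convex function of $\log r$. It is bounded as $r\to0$, hence nondecreasing. Thus $EW\geq2p\alpha W$, and so $Y\geq2p\alpha X$ for $X=\int r^{-2}\psi\,d\gamma_b$. On the other hand, integration by parts in $r$ gives $Y=2bZ-2nX$. Eliminating $X$, we find that
 \begin{equation}
  \label{eqn:Y_bound}
  Y\geq\frac{2bp\alpha}{n+p\alpha}Z .
 \end{equation}

 Third, we differentiate $L(p)=p^{-1}\log Z$. Both $\psi$ and $\gamma_b$ depend on $p$, and
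 \[ p^2ZL^\prime(p)=\Ent_b(\psi)+\int_{\mC}(m-br^2)\psi\,d\gamma_b=\Ent_b(\psi)-\frac{1}{4b}\int_{\mC}\Delta\psi\,d\gamma_b . \]
 The last equality uses $\Delta e^{-br^2}=4b(br^2-m)e^{-br^2}$. By Lemma~\ref{lem:lsi}, \eqref{eqn:full_gradient} and~\eqref{eqn:radial_gradient}, the right-hand side is at most $-n\eta Y/(2b)$. Hence~\eqref{eqn:Y_bound} gives
 \[ L^\prime(p)\leq-\frac{n\eta\alpha}{p(n+p\alpha)}=\eta\alpha\,\frac{d}{dp}\log\left(\frac np+\alpha\right). \]
 Integrate from $1$ to $q$ and exponentiate. Then use $|\sigma|^2\leq w$ on the left-hand side and let $\varepsilon\to0$ on the right-hand side.
\end{proof}

For $0<\beta<1$, set
\[ \rho(\beta)=\left(\frac{n\beta+\delta}{n+\delta}\right)^{\eta\delta}\in(0,1] . \]

\begin{cor}
 \label{cor:gaussian_product}
 Let $G$ be a series of functions and $\tau$ a series of one-forms, both of exponential type, and suppose that the terms of $\tau$ have degree at least $\delta$. For all $a,b>0$,
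 \[ \int_{\mC}|G\tau|^2\,d\gamma_{a+b}\leq\rho\left(\frac{b}{a+b}\right)\int_{\mC}|G|^2\,d\gamma_a\int_{\mC}|\tau|^2\,d\gamma_b . \]
 If equality holds and neither $G$ nor $\tau$ vanishes identically, then $|G|^{1/a}$ is a positive constant multiple of $|\tau|^{1/b}$.
\end{cor}

\begin{proof}
 Let $p=(a+b)/a$ and $q=(a+b)/b$, so that $pa=qb=a+b$. By H\"older's inequality,
 \[ \int|G\tau|^2\,d\gamma_{a+b}\leq\left(\int|G|^{2p}\,d\gamma_{pa}\right)^{1/p}\left(\int|\tau|^{2q}\,d\gamma_{qb}\right)^{1/q}. \]
 Apply Proposition~\ref{prop:hyper} to $G$ with $\alpha=0$ and to $\tau$ with $\alpha=\delta$. The last assertion is the case of equality in H\"older's inequality.
\end{proof}

\section{The product inequality}
\label{sec:product}

We now pass from the whole cone to its unit ball. Given $s>0$ and a rapidly convergent series $\sigma$, define
\begin{equation}
 \label{eqn:Ns}
 N_s(\sigma)=\sum_\lambda\frac{(m)_\lambda}{(s)_\lambda}\lVert\sigma_\lambda\rVert^2 .
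\end{equation}
This is finite because $(m)_\lambda/(s)_\lambda$ grows at most polynomially. Note that $N_m(\sigma)=\lVert\sigma\rVert^2$.

\begin{thm}
 \label{thm:product}
 Let $G$ be a series of functions and $\tau$ a series of one-forms, both rapidly convergent, and suppose that the terms of $\tau$ have degree at least $\delta$. For all $s,t>0$,
 \begin{equation}
  \label{eqn:product}
  N_{s+t}(G\tau)\leq c_{s,t}\,N_s(G)\,N_t(\tau),
 \end{equation}
 where
 \[ c_{s,t}=\frac{\Gamma(s+t)}{\Gamma(s)\Gamma(t)}\int_0^1(1-\beta)^{s-1}\beta^{t-1}\rho(\beta)\,d\beta . \]
 Suppose in addition that $M$ is round, $G_0\neq0$, $\tau\not\equiv0$, and equality holds in~\eqref{eqn:product}. Then $G=G_0(1-\ell)^{-s}$ for a linear function $\ell$ on $\bC^m$ with $\sup_M|\ell|<1$.
\end{thm}

\begin{proof}
 Let $\bE$ denote integration over $(a,b)\in(0,\infty)^2$ against the probability measure
 \[ \frac{a^{s-1}b^{t-1}e^{-a-b}}{\Gamma(s)\Gamma(t)}\,da\,db , \]
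 and write $\rho=\rho(b/(a+b))$. This measure is a product both in the variables $(a,b)$ and in the variables $(a+b,b/(a+b))$. Hence
 \begin{equation}
  \label{eqn:moments}
  \bE\bigl[a^\lambda b^{\lambda^\prime}\bigr]=(s)_\lambda(t)_{\lambda^\prime}, \qquad \bE\bigl[(a+b)^\nu\rho\bigr]=(s+t)_\nu\,c_{s,t} .
 \end{equation}
 Define
 \[ G^{(a)}=\sum_\lambda\frac{a^\lambda}{(s)_\lambda}G_\lambda, \qquad \tau^{(b)}=\sum_\lambda\frac{b^\lambda}{(t)_\lambda}\tau_\lambda . \]
 For $x>0$ and $\lambda\geq0$ we have
 \[ \Gamma(s+\lambda)\geq x^\lambda\int_x^\infty y^{s-1}e^{-y}\,dy\geq C^{-1}x^\lambda e^{-2x}, \]
 with $C$ depending only on $s$. Thus $G^{(a)}$, and likewise $\tau^{(b)}$, is of exponential type. By~\eqref{eqn:parseval} and~\eqref{eqn:moments},
 \begin{equation}
  \label{eqn:average_norms}
  \bE\left[\int_{\mC}|G^{(a)}|^2\,d\gamma_a\int_{\mC}|\tau^{(b)}|^2\,d\gamma_b\right]=N_s(G)\,N_t(\tau).
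 \end{equation}

 Let $\omega_\nu^{a,b}$ be the term of degree $\nu$ in $G^{(a)}\tau^{(b)}$. It is a finite sum, and~\eqref{eqn:moments} gives $\bE[\omega_\nu^{a,b}]=(G\tau)_\nu$. The Cauchy--Schwarz inequality therefore yields
 \[ \lVert(G\tau)_\nu\rVert^2\leq\bE\bigl[(a+b)^\nu\rho\bigr]\;\bE\left[(a+b)^{-\nu}\rho^{-1}\lVert\omega_\nu^{a,b}\rVert^2\right]. \]
 Multiply by $(m)_\nu/(s+t)_\nu$ and sum over $\nu$. Using~\eqref{eqn:moments}, Tonelli's theorem and~\eqref{eqn:parseval}, we obtain
 \[ N_{s+t}(G\tau)\leq c_{s,t}\,\bE\left[\rho^{-1}\int_{\mC}|G^{(a)}\tau^{(b)}|^2\,d\gamma_{a+b}\right]. \]
 Corollary~\ref{cor:gaussian_product} and~\eqref{eqn:average_norms} now give~\eqref{eqn:product}.

 Assume next the hypotheses of the last assertion, and normalise $G_0=1$. Here $\mC=\bC^m\setminus\{0\}$ with $m\geq2$. By Hartogs' theorem, the $G_\lambda$ are homogeneous polynomials. Thus $K=G^{(1)}$ is entire, $K(0)=1$, and $G^{(a)}(z)=K(az)$. Since~\eqref{eqn:average_norms} is finite, equality in~\eqref{eqn:product} forces equality in Corollary~\ref{cor:gaussian_product} for $G^{(a)}$ and $\tau^{(b)}$ for almost every $(a,b)$. Fix $b$ such that this happens for almost every $a$. For those $a$, the functions $z\mapsto|K(az)|^{1/a}$ are all proportional to $|\tau^{(b)}|^{1/b}$ and all take the value one at the origin, so they coincide. By continuity,
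 \[ |K(z)|=|K(az)|^{1/a} \qquad\text{for all $a>0$}. \]
 Letting $a\to0$ gives $|K|=e^{\Real\ell}$, where $\ell$ is the linear term of $K$. Hence $K=e^\ell$; that is, $G_k=(s)_k\ell^k/k!$ for all integers $k\geq0$. Since $(s)_k/k!\sim k^{s-1}/\Gamma(s)$ and $G$ is rapidly convergent, $\sup_M|\ell|<1$. Summing the binomial series gives $G=(1-\ell)^{-s}$.
\end{proof}

\section{The Beckner--Onofri inequality and uniqueness}
\label{sec:proofs}

The factorisation of $P^\prime$ enters through~\eqref{eqn:spectrum}. It identifies~\eqref{eqn:key} with the case $(s,t)=(m,1)$ of Theorem~\ref{thm:product}, for which $c_{m,1}=c_M$.

\begin{prop}
 \label{prop:key}
 Let $(M^{2n+1},H,\theta)$ be a compact Einstein pseudohermitian manifold with $P=n/2$. Then~\eqref{eqn:key} holds for all $\Upsilon\in\mP$. If $M$ is round and equality holds, then $e^\Upsilon$ is a constant multiple of $|1-\ell|^{-2}$ for a linear function $\ell$ with $\sup_M|\ell|<1$.
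\end{prop}

\begin{proof}
 By Lemma~\ref{lem:expansion}, $m\Upsilon=F+\overline F$ for a CR function $F$. Set $G=e^F$ and extend $F$ and $G$ to $\{r\leq1\}$. Then $dG=G\,dF$ as series, and
 \begin{equation}
  \label{eqn:N_m}
  N_m(G)=\int_Me^{m\Upsilon}\,d\mu .
 \end{equation}
 For $\lambda\geq1$ we have
 \[ \frac{(m)_{\lambda-1}}{(m+1)_{\lambda-1}}=\frac{m}{\lambda+n}, \qquad \frac{(m)_{\lambda-1}}{(1)_{\lambda-1}}=\frac{(\lambda)_m}{n!\,(\lambda+n)} . \]
 Thus~\eqref{eqn:dF_norm} gives
 \[ N_{m+1}(dG)=m\sum_{\lambda>0}\lambda\lVert G_\lambda\rVert^2, \qquad N_1(dF)=\sum_{\lambda>0}\lambda\frac{(\lambda)_m}{n!}\lVert F_\lambda\rVert^2 . \]
 By~\eqref{eqn:spectrum}, $-m\Delta_b\Upsilon=2n\Real EF$ on $M$. Since $|G|^2EF=\overline G\,EG$, we deduce that
 \begin{equation}
  \label{eqn:N_m+1}
  \int_Me^{m\Upsilon}(-\Delta_b\Upsilon)\,d\mu=\frac{2n}{m}\sum_{\lambda>0}\lambda\lVert G_\lambda\rVert^2=\frac{2n}{m^2}N_{m+1}(G\,dF).
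 \end{equation}
 Using~\eqref{eqn:spectrum} again,
 \begin{equation}
  \label{eqn:N_1}
  \frac{1}{Q^\prime}\int_M(-\Delta_b\Upsilon)P^\prime\Upsilon\,d\mu=\frac{2n}{m^2}\sum_{\lambda>0}\lambda\frac{(\lambda)_m}{n!}\lVert F_\lambda\rVert^2=\frac{2n}{m^2}N_1(dF).
 \end{equation}
 By~\eqref{eqn:N_m}--\eqref{eqn:N_1}, inequality~\eqref{eqn:key} is exactly~\eqref{eqn:product} with $\tau=dF$ and $(s,t)=(m,1)$.

 Suppose that $M$ is round and that equality holds. If $\Upsilon$ is constant, take $\ell=0$. Otherwise $dF\not\equiv0$, while letting $r\to0$ shows that $G_0=e^{F_0}\neq0$. Theorem~\ref{thm:product} gives $G=G_0(1-\ell)^{-m}$, and the claim follows from $e^\Upsilon=|G|^{2/m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onofri}]
 We may assume that $P=n/2$. By Proposition~\ref{prop:key}, only~\eqref{eqn:onofri} remains to be proved. With $F$ as above, set
 \[ \Upsilon_t=\frac1m\sum_\lambda e^{-n\lambda t}\left(F_\lambda+\overline{F_\lambda}\right), \qquad t\geq0 . \]
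 By~\eqref{eqn:rapid} and~\eqref{eqn:spectrum}, this is a smooth path in $\mP$ with $\Upsilon_0=\Upsilon$ and $\partial_t\Upsilon_t=\Delta_b\Upsilon_t$, and $\Upsilon_t\to\oUpsilon$ in $C^\infty(M)$ as $t\to\infty$. Consider
 \[ \mathcal D(t)=\frac{mc_M}{2Q^\prime}\int_M\Upsilon_tP^\prime\Upsilon_t\,d\mu-\log\int_Me^{m(\Upsilon_t-\oUpsilon)}\,d\mu . \]
 Since $P^\prime$ is symmetric,
 \[ \frac1m\mathcal D^\prime(t)=\frac{\int_Me^{m\Upsilon_t}(-\Delta_b\Upsilon_t)\,d\mu}{\int_Me^{m\Upsilon_t}\,d\mu}-\frac{c_M}{Q^\prime}\int_M(-\Delta_b\Upsilon_t)P^\prime\Upsilon_t\,d\mu , \]
 which is nonpositive by~\eqref{eqn:key}. As $\mathcal D(t)\to0$ when $t\to\infty$, we conclude that $\mathcal D(0)\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stability}]
 Because $Q^\prime$ is constant, we have
 \[ \II(\Upsilon)=\left(\int_M\dvol_\theta\right)\left(\int_M\Upsilon P^\prime\Upsilon\,d\mu-\frac{2Q^\prime}{m}\log\int_Me^{m(\Upsilon-\oUpsilon)}\,d\mu\right). \]
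 Thus~\eqref{eqn:stability} follows from~\eqref{eqn:onofri}.

 Now normalise $P=n/2$ and suppose that~\eqref{eqn:mean_field} holds. Let $A$ be the left-hand side of~\eqref{eqn:key} and let $B$ be the quantity in~\eqref{eqn:N_1}. Then $0\leq A\leq c_MB$ by~\eqref{eqn:N_m+1} and~\eqref{eqn:key}, and $B=0$ only if $\Upsilon$ is constant. By Lemma~\ref{lem:expansion} and~\eqref{eqn:spectrum}, the function $-\Delta_b\Upsilon$ belongs to $\mP$ and has mean zero. Integrating~\eqref{eqn:mean_field} against it gives
 \begin{equation}
  \label{eqn:tested}
  B=tA .
 \end{equation}
 Hence $B\leq\max\{t,0\}\,c_MB$, and so $B=0$ if $t<1/c_M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obata}]
 Since $P_{2n+2}$ is formally self-adjoint and annihilates $\mP$, the transformation formula~\eqref{eqn:transformation} gives
 \[ \int_Mv\,\hQ^\prime\dvol_{\htheta}=\int_Mv\left(Q^\prime+P^\prime\Upsilon\right)\dvol_\theta \qquad\text{for all $v\in\mP$}. \]
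 By~\eqref{eqn:case_gover}, $P^\prime\Upsilon$ has mean zero. Taking $v=1$ to determine the constant, we see that (3) is equivalent to~\eqref{eqn:mean_field} with $t=1$. This is also the condition that $\Upsilon$ be a critical point of $\II$. In particular, (4) implies (3). It is clear that (5) implies (1) and that (2) implies (3), while (1) implies (2) by~\eqref{eqn:case_gover}. It remains to show that $\II\geq0$, that (3) implies (5), and that (5) implies $\II(\Upsilon)=0$.

 Suppose first that $P=0$. Then $Q^\prime=0$ and $P^\prime$ is a positive multiple of $(-\Delta_b)^m$. Therefore $\II(\Upsilon)=\int\Upsilon P^\prime\Upsilon\dvol_\theta$ is nonnegative and vanishes exactly on the constants. If (3) holds, then integrating~\eqref{eqn:mean_field} against $\Upsilon$ gives $\II(\Upsilon)=0$. This proves the theorem in this case.

 Suppose now that $P>0$ and normalise $P=n/2$. By~\eqref{eqn:stability}, $\II\geq0$, and $\II$ vanishes on constants. If $M$ is not round, then $c_M<1$. Corollary~\ref{cor:stability} with $t=1$ shows that (3) forces $\Upsilon$ to be constant, and we are done.

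 Finally, let $M$ be round, so that $c_M=1$. The constant multiples of the pullbacks of $\theta$ by CR automorphisms are exactly the constant multiples of the forms $|1-\ell|^{-2}\theta$ with $\ell$ linear and $\sup_M|\ell|<1$; see~\cite[Section~1]{BFM}. If (3) holds, then~\eqref{eqn:tested} with $t=1$ says that equality holds in~\eqref{eqn:key}. Hence (5) follows from Proposition~\ref{prop:key}. Conversely, suppose that $\Upsilon=\kappa-2\log|1-\ell|$ with $\kappa\in\bR$. Each function $\kappa-2\log|1-s\ell|$, $0\leq s\leq1$, satisfies (5), and hence is a critical point of $\II$. Thus $\II$ is constant along this path, and $\II(\Upsilon)=\II(\kappa)=0$.
\end{proof}

\section{Negative curvature in dimension three}
\label{sec:dim3}

Our example uses the following theorem of Case, Hsiao and Yang~\cite[Theorem~1.1]{CHY}. Let $(M^3,H,\theta)$ be a compact embeddable pseudo-Einstein manifold. Suppose that $\int\Upsilon P^\prime\Upsilon\dvol_\theta>0$ for all nonconstant $\Upsilon\in\mP$ and that $\int Q^\prime\dvol_\theta<16\pi^2$. Then $\II$ has a smooth minimiser $\Upsilon\in\mP$, and $e^\Upsilon\theta$ has constant $Q^\prime$-curvature modulo $\mP^\perp$. We exhibit an Einstein contact form which satisfies these hypotheses but is an unstable critical point of $\II$.

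\begin{proof}[Proof of Proposition~\ref{prop:example}]
 Let $V=\{x^2+y^3+z^{13}=0\}\subset\bC^3$, on which $\bC^\ast$ acts with weights $(39,26,6)$. The surface $V$ is normal and its link is a homology sphere. The quotient $\Sigma=(V\setminus\{0\})/\bC^\ast$ is the Riemann sphere with cone points of orders $2$, $3$ and $13$, and $V\setminus\{0\}$ is the complement of the zero section in an orbifold line bundle of degree $-1/78$ over $\Sigma$ (see~\cite{Milnor}). The orbifold Euler characteristic of $\Sigma$ is
 \[ \chi=\frac12+\frac13+\frac1{13}-1=-\frac7{78}. \]

 Give $\Sigma$ its hyperbolic metric, and give the line bundle a Hermitian metric whose curvature is a constant multiple of the area form. Let $M\subset V$ be the unit circle bundle, and let $\theta$ be the connection form for which $T$ generates the circle action with period $2\pi$. Then $M$ is strictly pseudoconvex and embedded in $\bC^3$. The torsion vanishes because $T$ preserves the CR structure. The form $d\theta$ descends to a K\"ahler form of constant curvature on $\Sigma$ with total area $2\pi/78$, and its Ricci form is $R\,d\theta$. Thus $\theta$ is Einstein, and the Gauss--Bonnet theorem gives $R=78\chi=-7$. Hence $P=-7/4$, and~\eqref{eqn:case_gover} gives $Q^\prime=49$. Since $\int_M\dvol_\theta=4\pi^2/78$,
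 \[ \int_MQ^\prime\dvol_\theta=\frac{98\pi^2}{39}<16\pi^2 . \]

 As $H^1(M;\bR)=0$, every element of $\mP$ is the real part of a CR function $F$. The Fourier component $F_k$ of weight $k$ extends to a holomorphic function of weight $k$ on $V\setminus\{0\}$. By normality, it is a weighted homogeneous polynomial. Thus $F_0$ is constant, and $F_k=0$ unless $k=0$ or $k\geq6$. Since $-\Delta_bF_k=kF_k$, formula~\eqref{eqn:case_gover} gives
 \[ P^\prime\Real F_k=2k(2k-7)\Real F_k . \]
 Therefore $P^\prime\geq0$ and $\ker P^\prime=\bR$, and $\II$ has a minimiser $\Upsilon$.

 The function $v=\Real z$ has mean zero and satisfies $P^\prime v=60v$. Expanding~\eqref{eqn:II} yields
 \[ \II(\varepsilon v)=(60-2\cdot49)\,\varepsilon^2\int_Mv^2\dvol_\theta+O(\varepsilon^3). \]
 Hence $\II(\Upsilon)<0$, and $\Upsilon$ is not constant.

 Suppose that $e^\Upsilon\theta$ were Einstein. Then $u=e^{\Upsilon/2}$ would solve the CR Yamabe equation $-\Delta_bu+Pu=\hP u^3$ with $\hP$ constant. Integration shows that $\hP<0$. Evaluating at a maximum and at a minimum of $u$ gives $\max u^2\leq P/\hP\leq\min u^2$. Thus $\Upsilon$ would be constant, a contradiction.
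\end{proof}

Two questions are left open by our arguments.

\begin{remark}
 Linearising~\eqref{eqn:onofri} at the constants shows that the best constant which can replace $c_M$ is at least $m!/(\lambda_1)_m$. Thus $c_M$ is optimal on the sphere. We do not claim that it is optimal on any other manifold.
\end{remark}

\begin{remark}
 Case and Gover also factorise the subcritical CR GJMS operators $P_{2k}$, $k\leq n$, and one can ask for the analogue of Theorem~\ref{thm:obata} for the curvatures $P_{2k}(1)$ with $k\geq2$. Our proof does not address this question. It uses that $e^{(n+1)\Upsilon}$ is the squared modulus of a CR function, whereas the subcritical problems allow arbitrary conformal factors.
\end{remark}

\end{document}
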